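\documentclass[reqno,10pt]{amsart}
\usepackage{amsmath,amsfonts,amssymb}
\usepackage[utf8]{inputenc}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}

\newcommand{\IA}{{\mathbb A}}
\newcommand{\IC}{{\mathbb C}}
\newcommand{\IF}{{\mathbb F}}
\newcommand{\IK}{{\mathbb K}}
\newcommand{\IP}{{\mathbb P}}
\newcommand{\IQ}{{\mathbb Q}}
\newcommand{\IZ}{{\mathbb Z}}
\newcommand{\ko}{\mathcal{O}}
\newcommand{\kf}{\mathcal{F}}
\newcommand{\kg}{\mathcal{G}}
\newcommand{\kh}{\mathcal{H}}
\newcommand{\kl}{\mathcal{L}}
\newcommand{\kn}{\mathcal{N}}
\newcommand{\kr}{\mathcal{R}}
\newcommand{\kt}{\mathcal{T}}
\newcommand{\kx}{\mathcal{X}}
\newcommand{\ky}{\mathcal{Y}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\h}{\mathfrak{h}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\Ex}{\mathfrak{E}}
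\newcommand{\Mbar}{\overline{M}}
\newcommand{\vir}{\mathrm{vir}}
\newcommand{\rig}{\mathrm{rig}}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\ev}{ev}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\td}{td}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\Tor}{Tor}

\begin{document}
\title[Gromov--Witten classes of symplectic resolutions]
{Rationality of the Gromov--Witten Classes of Symplectic Resolutions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the equivariant Gromov--Witten classes of an arbitrary conical
symplectic resolution are rational functions of the K\"ahler parameters in
every genus. All their poles already occur in the traces of quantum
multiplication by divisors. The proof counts sections of bundles whose fibre
is the universal Poisson deformation.
\end{abstract}

\maketitle

\section{Introduction}

Our aim is to show that the generating series of curve counts on a conical
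symplectic resolution are rational functions, in all genera and with one
common divisor of poles. We deduce this from a stronger finiteness property:
once the curves are twisted by a sufficiently positive line bundle, the series
become Laurent polynomials.

A \emph{conical symplectic resolution} is a smooth connected complex variety
$Y$ with an algebraic symplectic form $\omega$ and a $\IC^*$-action, subject to
the following conditions. The map $\pi:Y\to X=\Spec\Gamma(Y,\ko_Y)$ is
projective and birational, all non-constant homogeneous functions have positive
weight, and $\omega$ has weight $l>0$. We fix a torus $T$ that acts on $Y$,
scales $\omega$ by a character $\hbar$, and induces the $\IC^*$-action through
a cocharacter $\sigma$. The choice $T=\IC^*$ is allowed. Cohomology and Chow
groups have rational coefficients. We write $\IF$ for the fraction field of
$H^*_T(\mathrm{pt})$ and put $H=H_T^*(Y)\otimes_{H_T^*(\mathrm{pt})}\IF$.

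Choose ample $T$-linearised line bundles $\kl_1,\dots,\kl_r$ whose classes form
a basis of $H^2(Y)$. We identify a curve class with its vector of degrees
$\beta\in\IZ^r$ and write $q^\beta=\prod q_i^{\beta_i}$. For $2g-2+n>0$ and
$\gamma_1,\dots,\gamma_n\in H$, the \emph{Gromov--Witten class} is the series
\begin{equation}
\Omega_{g,n}(\gamma_1,\dots,\gamma_n)=\sum_\beta q^\beta\,
\mathrm{st}_*\Big(\prod_i\ev_i^*\gamma_i\cap[\Mbar_{g,n}(Y,\beta)]^{\vir}\Big)
\end{equation}
in $H^*(\Mbar_{g,n})\otimes\IF[[q]]$. The push-forward along the stabilisation
map $\mathrm{st}$ is defined by localisation.

The class $\Omega_{0,3}$ describes the small quantum product $*$. Okounkov
\cite{Okounkov} conjectured that, for every $Y$, quantum multiplication by a
divisor is a rational function of $q$ of a specific shape, with simple poles
along finitely many subtori translated by torsion points. Formulas of this
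shape have been found family by family: for the Springer resolution by
Braverman, Maulik and Okounkov \cite{BMO}, and for quiver varieties \cite{MO},
hypertoric varieties \cite{McBreenShenfeld}, cotangent bundles of partial flag
varieties \cite{Su} and slices in the affine Grassmannian \cite{Danilenko}. In
higher genus, Maulik \cite{Maulik} solved the theory of the $A_n$-surfaces.
Pandharipande and Tseng \cite{PT} proved rationality for the Hilbert scheme of
points in $\IC^2$ by means of the Givental--Teleman classification of
semisimple theories. We know of no published rationality theorem for general
$Y$.

\begin{theorem}\label{th:main} --- For every conical symplectic resolution $Y$
there is a polynomial $\Delta\in\IQ[q]$ with $\Delta(0)=1$ such that
$$\Omega_{g,n}(\gamma_1,\dots,\gamma_n)\in
H^*(\Mbar_{g,n})\otimes\IF[q,\Delta^{-1}]$$
for all $g,n$ with $2g-2+n>0$ and all $\gamma_1,\dots,\gamma_n\in H$.
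\end{theorem}

The fixed points of $T$ need not be isolated, the cohomology need not be
generated by divisors, and no semisimplicity is assumed. As the statement
concerns classes on $\Mbar_{g,n}$, it covers all ancestor invariants and Hodge
integrals. In particular, these series converge on a neighbourhood of $q=0$
that depends neither on $g$ nor on $n$.

The poles are governed by the universal Poisson deformation
$\ky\to H^2(Y,\IC)$ of $Y$. Its fibres are affine except over finitely many
hyperplanes, which we call the \emph{walls}.

\begin{theorem}\label{th:poles} --- The polynomial $\Delta$ can be chosen so
that its zero set in $(\IC^*)^r$ is the union of the polar sets of the
functions $\tr(c_1^T(\kl_i)\,*)$, $i=1,\dots,r$. Each component of this set
lies in a hypersurface $q^\alpha=c$, where $\alpha^\perp$ is a wall and
$c\in\IC^*$.
\end{theorem}

Thus no new poles appear in higher genus. For $(g,n)=(0,3)$ the two theorems
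contain the rationality part of Okounkov's conjecture. We do not prove its
finer predictions, that the constants $c$ are roots of unity and that the poles
of the divisor operators are simple.

The Poisson deformation is used in \cite{BMO} to compute the term of first
order in $\hbar$. In higher genus, terms of high order matter, and we use the
deformation differently. A line bundle $L$ on a curve $C$ defines, through
$\sigma$, a fibre bundle over $C$ with fibre $Y$. Counting its sections as $C$
moves in a family over a base $B$ gives a Laurent series
$\Omega(C,L;\gamma_1,\dots,\gamma_n)$ with coefficients in $H^*(B)\otimes\IF$
(see section \ref{section:Twisted}). Put $N=\dim Y+r=\dim\ky$.

\begin{theorem}\label{th:polynomial} --- Let $C\to B$ be a family of
$n$-pointed nodal curves of genus $g$, with at most $e$ nodes in each fibre.
Suppose that $L$ has degree greater than $N(g+n+e)$ on every component of every
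fibre. Then $\Omega(C,L;\gamma_1,\dots,\gamma_n)$ is a Laurent polynomial in
$q$.
\end{theorem}

For $C=\IP^1$ and $n=2$ these series are the matrix entries of the Seidel
operators \cite{Seidel} and of the shift operators of \cite{BMO,MO,Iritani}.
Their determinant will be the denominator $\Delta$, up to a monomial.

The reason behind Theorem \ref{th:polynomial} is that $\ky$ is a small
resolution of its affinisation. If all spaces of sections had the expected
dimension, a general section would miss the exceptional locus, and bubbles
could not contribute. This is the mechanism behind Li and Ruan's comparison of
threefold flops \cite{LiRuan}. The expected dimension fails, however, already
for the $A_n$-surfaces. In symplectic topology one repairs such a failure by a
Hamiltonian perturbation, and Pardon \cite{Pardon} obtains transversality in
complex geometry by regluing the target. We use a formal and equivariant
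version of these ideas in sections \ref{section:Perturbations} and
\ref{section:Dimension}. Sections \ref{section:Denominator} and
\ref{section:Untwisting} then remove the twist.

\section{Poisson deformations}\label{section:Poisson}

We collect here the facts about symplectic resolutions that will be used. Let
$\dim Y=2m$ and $\h=H^2(Y,\IC)$. We assume $r>0$, since otherwise there is
nothing to prove. The following statement is taken from
\cite{Namikawa-Flops,Namikawa-Affine,Namikawa-Birational}; see also
\cite{Namikawa-Notes} for the construction of the equivariant structure.

\begin{theorem} {\em (Namikawa)} \label{th:Namikawa} --- There is a smooth
morphism $\ky\to\h$ with a relative symplectic form $\omega$ and with central
fibre $Y$, such that the class of $\omega$ on the fibre $Y_t$ is $t$. The
$T$-action extends to $\ky$ and acts on $\h$ through $\hbar$. The ring
$R=\Gamma(\ky,\ko_\ky)$ is finitely generated and positively graded by
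$\sigma$. The map $\pi:\ky\to\kx=\Spec R$ is projective, each $Y_t\to X_t$ is a
symplectic resolution, and it is an isomorphism unless $t$ lies on one of
finitely many hyperplanes.
\end{theorem}

These hyperplanes are the walls. By Grauert--Riemenschneider vanishing,
$H^i(\ky,\ko_\ky)=0$ for $i>0$, and likewise for $Y$. The $\kl_i$ extend to
ample $T$-linearised line bundles on $\ky$, denoted by the same letters. The
form $\omega^m$ and a volume form on $\h$ define a volume form on $\ky$ of
weight $(m+r)l$.

\begin{theorem} {\em (Kaledin \cite[\S 2]{Kaledin})} \label{th:Kaledin} ---
The odd cohomology of $Y$ vanishes. Each map $Y_t\to X_t$ is semismall. The
loci in $X_t$ where the Poisson tensor has constant rank are smooth, and their
components are symplectic leaves. On any smooth variety mapping into the
preimage of a leaf, the pull-backs of $\omega$ and of the symplectic form of
the leaf agree.
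\end{theorem}

For the last assertion, \cite[Lemma 2.9]{Kaledin} shows that on a resolution of
each component of the preimage, $\omega$ comes generically from a form on the
leaf. Evaluating on Hamiltonian vector fields identifies this form. The
equality then holds on the whole resolution, and hence on every smooth variety
mapping into the component.

Let $E\subset\ky$ be the exceptional locus of $\pi$ and let
$F=E\times_\kx E$, both with their reduced structure.

\begin{lemma}\label{lemma:Small} --- One has $\dim F\le N-1$ and
$\dim E\le N-2$.
\end{lemma}

\begin{proof} The variety $F$ lies over the walls, and its fibres over $\h$
have dimension at most $2m$ by semismallness. The fibres of $F\to E$ have
positive dimension.
\end{proof}

We stratify $E$ and $F$ by their iterated singular loci. The strata are smooth.
They are preserved by $T$ and by the Hamiltonian vector fields of the functions
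in $R$, which act diagonally on $F$.

\section{Twisted Gromov--Witten classes}\label{section:Twisted}

By a \emph{family} we mean a projective family $C\to B$ of connected nodal
curves of genus $g$, with disjoint sections $p_1,\dots,p_n$ in its smooth
locus. The base $B$ is a smooth separated Deligne--Mumford stack of finite
type. The fibres need not be stable.

An \emph{expansion} of a fibre $C_b$ is a morphism
$\rho:\widetilde C\to C_b$ of $n$-pointed nodal curves of genus $g$ that
contracts finitely many trees of rational curves and is an isomorphism
elsewhere. We call these trees the \emph{bubbles}, and the remaining components
the \emph{main components}. Expansions form an Artin stack $\Ex_C$ over $B$. If
$C$ is stable, then $\Ex_C=\mathfrak M_{g,n}\times_{\Mbar_{g,n}}B$, where
$\mathfrak M_{g,n}$ is the stack of prestable curves. The general case reduces
locally to this one by adding auxiliary sections. Hence $\Ex_C\to B$ is a flat
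local complete intersection of relative dimension $0$ \cite{Behrend}. The
trivial expansions form a dense open substack.

Let $L$ be a line bundle on $C$. For a $T$-variety $Z$, let $Z_L\to C$ be the
bundle with fibre $Z$ associated with $L$ through $\sigma$. We normalise it so
that a function of weight $w$ on $Z$ gives a map $Z_L\to L^w$. The torus $T$
acts on the fibres of $Z_L$. A \emph{stable section} of $Y_L$ is an expansion
together with a lift $u:\widetilde C\to Y_L$ of $\rho$ that is non-constant on
every contracted component with fewer than three special points. Its degree
$\beta\in\IZ^r$ is the vector of degrees of the bundles $u^*(\kl_i)_L$. These
degrees are bounded below, since a power of $\kl_i$ is generated by finitely
many weight vectors.

Stable sections of degree $\beta$ form a Deligne--Mumford stack $M_\beta(Y_L)$
of stable maps. It has the usual perfect obstruction theory relative to
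$\Ex_C$, given by $R\Gamma(\widetilde C,u^*T_{Y_L/C})$, and hence an
equivariant virtual class \cite{BF}. The $T$-fixed sections lie in
$\pi^{-1}(0)_L$ and form a stack that is proper over $B$. The push-forward
$\mathrm{pr}_*$ to $B$ is therefore defined by localisation. With the
evaluation maps $\ev_i:[M_\beta(Y_L)/T]\to[Y/T]$ we put
\begin{equation}
\Omega(C,L;\gamma_1,\dots,\gamma_n)=\sum_\beta q^\beta\,
\mathrm{pr}_*\Big(\prod_i\ev_i^*\gamma_i\cap[M_\beta(Y_L)]^\vir\Big).
\end{equation}
This is an element of $H^*(B)\otimes\IF[[q]][q^{-1}]$.

We regard elements of $\IF$ as functions of $a\in\mathrm{Lie}(T)$. For a line
bundle $A$ on $B$, twisting by $A$ replaces $a$ by $a\pm c_1(A)\sigma$; the
sign depends on conventions and plays no role. This \emph{shift by $A$} is
defined on $\IF$ by a finite Taylor expansion. The class $\Omega$ is
$\IF$-linear in $\gamma_i$ up to the shift by $p_i^*L$. Fix a homogeneous basis
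$\{e_\mu\}$ of the free $H_T^*(\mathrm{pt})$-module $H_T^*(Y)$, and let
$\{e^\mu\}\subset H$ be the dual basis for the Poincar\'e pairing.

\begin{proposition}\label{prop:Axioms} --- The twisted classes have the
following properties.
\begin{enumerate}
\item They commute with pull-back along any morphism of smooth bases.
\item If $C$ is obtained by gluing two families $C_1$ and $C_2$ along a marked
section of each, then
$\Omega(C,L;\dots)=\sum_\mu\Omega(C_1,L;\dots,e_\mu)\,
\Omega(C_2,L;e^\mu,\dots)$.
\item Tensoring $L$ with a line bundle $A$ from $B$ changes $\Omega$ by the
shift by $A$.
\item For the universal curve over $\Mbar_{g,n}$ one has
$\Omega(C,\ko_C)=\Omega_{g,n}$.
\end{enumerate}
\end{proposition}

\begin{proof} The stack $\Ex_C$ is flat over $B$ and commutes with base change,
as does the obstruction theory. So (1) is the functoriality of virtual classes
\cite[\S 7]{BF}.

Part (2) is proved like the splitting axiom in \cite{Behrend}. The gluing map
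$\Ex_{C_1}\times_B\Ex_{C_2}\to\Ex_C$ is finite and birational. The pull-back of
the stack of stable sections is the fibre product of the stacks for $C_1$ and
$C_2$ over the fibre of $Y_L$ at the node. By the normalisation sequence, its
virtual class is the Gysin pull-back along the diagonal. The class of the
diagonal of $Y$ is $\sum e_\mu\otimes e^\mu$.

For (3), the stack $M_\beta(Y_{L\otimes A})$, with its obstruction theory and
evaluation maps, is the twist of $M_\beta(Y_L)$ by the $\IC^*$-torsor of $A$.
In (4), the stack of stable sections is $\Mbar_{g,n}(Y,\beta)$, with its
obstruction theory relative to $\mathfrak M_{g,n}$.
\end{proof}

\begin{lemma}\label{lemma:Horizontal} --- For $k\in\IZ$ there is a
$\IP^1$-bundle $P\to B$ with two marked sections and a line bundle $L_P$ of
relative degree $k$, such that
$$\Omega(C,L(kp_1);\gamma_1,\gamma_2,\dots)=
\sum_\mu\Omega(P,L_P;\gamma_1,e^\mu)\,\Omega(C,L;e_\mu,\gamma_2,\dots).$$
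\end{lemma}

\begin{proof} Blow up $C\times\IA^1$ along $p_1\times\{0\}$, and twist the
pull-back of $L$ by $k$ times the strict transform of $p_1\times\IA^1$. Over
$B\times\{1\}$ we get $(C,L(kp_1))$. Over $B\times\{0\}$ we get $(C,L)$ glued
to the exceptional divisor $P$. Now apply Proposition \ref{prop:Axioms} (1) and
(2).
\end{proof}

\section{Hamiltonian perturbations}\label{section:Perturbations}

In this section and the next, $(C,L)$ satisfies the hypothesis of Theorem
\ref{th:polynomial}. Pull-back to a smooth quasi-projective alteration of $B$,
and then to a Jouanolou torsor, is injective on cohomology. We may therefore
assume that $B$ is a connected smooth affine variety. Let $d$ be the total
degree of $L$ on a fibre. The hypothesis implies $H^1(C_b,L^w)=0$ for all $b$
and all $w\geq1$.

Let $M=M_\beta(\ky_L)$ be the stack of stable sections of $\ky_L$. Because of
the volume form on $\ky$, its virtual dimension is independent of $\beta$ and
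equals
\begin{equation}\label{eq:vdim}
v=\dim B+\chi,\qquad \chi:=(m+r)\,l\,d+N(1-g).
\end{equation}
Let $W$ be the $B$-scheme of finite type that parametrises a section $s$ of
$\kx_L$ over $C_b$ together with points $y_i\in\ky_L$ above the points
$s(p_i)$. Since $\kx_L$ is affine over $C$, the map $\pi\circ u$ descends to
$C_b$ for every stable section $u$. This defines a proper equivariant morphism
$f:M\to W$, through which the evaluation maps factor.

\begin{proposition}\label{prop:Vanishing} --- For all but finitely many $\beta$
one has $f_*[M]^\vir=0$ in $A^T_v(W)$.
\end{proposition}

This implies Theorem \ref{th:polynomial}. Indeed, the projection to
$\h_L=\h\otimes L^l$ defines a section $\lambda$ of the vector bundle on $M$
with fibres $\h\otimes H^0(C_b,L^l)$. Its zero locus is $M_\beta(Y_L)$. The two
obstruction theories are compatible by the tangent sequence of $\ky\to\h$ and
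the vanishing of $H^1(C_b,L^l)$. So the image of $[M_\beta(Y_L)]^\vir$ in
$A_*^T(W)$ is the product of $f_*[M]^\vir$ with an Euler class. Finally, the
classes $\gamma_i$ extend to the localised cohomology of $\ky$, because
$\ky^T=Y^T$.

We now perturb the bundle $\ky_L$. The Poisson bracket on $R$ has weight $-l$.
Therefore
$$\g=\bigoplus_w R_w\otimes L^{l-w}$$
is a quasi-coherent sheaf of Lie algebras on $C$. It acts on $\kx_L$ and
$\ky_L$ by Hamiltonian vector fields, which are vertical over $\h_L$. We give
$\g$ the $T$-action for which this action is equivariant. Choose generators
$x_j$ of $R$ that are eigenvectors of $T$, of weights $w_j$ under $\sigma$.
They define a map $\bigoplus_jL^{l-w_j}\to\g$. Choose a finite-dimensional
representation $V$ of $T$ and an equivariant surjection
\begin{equation}\label{eq:V}
V\otimes\ko(B)\longrightarrow H^1\big(C,\textstyle\bigoplus_jL^{l-w_j}\big).
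\end{equation}

Let $\m\subset\IC[V]$ be the ideal of the origin and let
$V_i=\Spec\IC[V]/\m^{i+1}$. The map \eqref{eq:V} defines a torsor under
$(\g\otimes\m/\m^2)^T$. As $B$ is affine, quasi-coherent sheaves on $C$ have no
second cohomology. The torsor therefore lifts successively to the sheaves of
nilpotent groups $\exp\big((\g\otimes\m/\m^{i+1})^T\big)$. Twisting by these
torsors gives an equivariant formal deformation
$$\widehat\ky_L\longrightarrow\widehat\kx_L\longrightarrow
\h_L\times\widehat V,\qquad\widehat V=\varinjlim V_i.$$
It is trivial over affine open subsets of $C$. Its transition maps preserve
$\omega$, the volume form, and the strata of $E$ and $F$.

Repeating the definitions of $M$ and $W$ over each $V_i$, we obtain a proper
morphism $\widehat f:\widehat M\to\widehat W$ of noetherian formal stacks over
$\widehat V$. Let $Z_\beta\subset\widehat W$ be the closed formal subscheme
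defined by the kernel of $\ko_{\widehat W}\to\widehat f_*\ko_{\widehat M}$. By
its dimension we mean the maximal dimension of its local rings.

\begin{lemma}\label{lemma:Support} --- If $\dim Z_\beta<v+\dim V$, then
$f_*[M]^\vir=0$.
\end{lemma}

\begin{proof} Let $\mathfrak c=\Spec\gr_\m\ko_{\widehat M}\subset M\times V$ be
the normal cone of $M$ in $\widehat M$, and let $0:M\to M\times V$ be the zero
section. We claim that $[M]^\vir=0^!\alpha$ for some
$\alpha\in A^T_{v+\dim V}(\mathfrak c)$. This suffices, for $f\times\mathrm{id}$
maps $\mathfrak c$ into $\Spec\gr_\m\ko_{Z_\beta}$, which has dimension less
than $v+\dim V$. So $\alpha$ pushes forward to zero.

The stacks of stable sections over the $V_i$ have quasi-smooth derived
enhancements over $V_i$, compatible with base change, namely the derived
mapping stacks relative to $\Ex_C\times V_i$ (cf.\ \cite{STV}). \'Etale
locally, the enhancement of $M$ is the derived zero locus of finitely many
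functions on a smooth affine scheme $U$. Such a presentation lifts successively
to $U\times V_i$. The limit of the derived structure sheaves is thus locally a
Koszul complex on $U\times\widehat V$. Its homology sheaves $\kh_i$ are
equivariant coherent sheaves on $\widehat M$, and almost all of them vanish. In
the Grothendieck group of equivariant coherent sheaves on $M$ we get
\begin{align*}
[\ko^\vir_M]&=\sum_{i,j}(-1)^{i+j}[\Tor_j^{\IC[V]}(\kh_i,\IC)]\\
&=\sum_{i,j}(-1)^{i+j}[\Tor_j^{\IC[V]}(\gr_\m\kh_i,\IC)].
\end{align*}
The second equality comes from the spectral sequence of the $\m$-adically
filtered Koszul complex, which converges by the Artin--Rees lemma. In other
words, $[\ko_M^\vir]=0^*\Gamma$, where $\Gamma=\sum(-1)^i[\gr_\m\kh_i]$ is a
class on $\mathfrak c$.

The stacks $[M/T]$ and $[\mathfrak c/T]$ are quotients of quasi-projective
schemes by linear groups. So we may apply the Riemann--Roch map $\tau$ of
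\cite{EG}, which commutes with closed embeddings and satisfies
$\tau(0^*\Gamma)=0^!(\td(V)^{-1}\cap\tau(\Gamma))$. The virtual Riemann--Roch
formula \cite{CFK,FG,RS} reads
$\tau(\ko_M^\vir)=\td(T^\vir_M)\cap[M]^\vir$, and the component of dimension
$v$ of this class is $[M]^\vir$. We take for $\alpha$ the component of
dimension $v+\dim V$ of $\td(V)^{-1}\cap\tau(\Gamma)$.
\end{proof}

The choice of $V$ enters through the next lemma. Let $s$ be the universal
section on $C\times_B\widehat W$, and put
$$\kg=s^*\Omega^1_{\widehat\kx_L/\h_L\times\widehat V}\otimes L^l.$$
The derivatives of the transition maps in the directions of $V$ are Hamiltonian
vector fields. The differentials of their Hamiltonians, restricted to $s$, form
a cocycle. This gives a Kodaira--Spencer map
$$\kappa:V\otimes\ko_{\widehat W}\longrightarrow R^1\mathrm{pr}_*\kg.$$

\begin{lemma}\label{lemma:KS} --- The map $\kappa$ is surjective, and it
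remains so after any base change.
\end{lemma}

\begin{proof} For a family of curves, $R^1\mathrm{pr}_*$ is right exact and
commutes with base change. By Nakayama's lemma it suffices to work modulo $\m$.
There the differentials $dx_j$ define a surjection
$\bigoplus L^{l-w_j}\to\kg$, and $\kappa$ is induced by the surjection
\eqref{eq:V}.
\end{proof}

\section{Dimension estimates}\label{section:Dimension}

By Lemma \ref{lemma:Support}, Proposition \ref{prop:Vanishing} is a consequence
of the following statement.

\begin{proposition}\label{prop:Dimension} --- For all but finitely many $\beta$
one has $\dim Z_\beta<v+\dim V$.
\end{proposition}

In order to speak of general points, we extend scalars to $\IC[[\epsilon]]$ and
pass to rigid analytic generic fibres \cite[\S 7]{deJong-Rigid}. We take these
over the completed algebraic closure $\IK$ of $\IC((\epsilon))$. Then
$\widehat V$ becomes an open polydisc. The bundle $\widehat\ky_L$ becomes a
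family of analytic fibre bundles, whose fibre is an open subset of the
analytification of $\ky_\IK$. The space $Z_\beta^\rig$ has dimension
$\dim Z_\beta$, and it is the image of $\widehat M^\rig$ because $\widehat f$
is proper.

Assume that $\dim Z_\beta\geq v+\dim V$. By generic smoothness, there is a
polydisc of dimension $\dim Z_\beta$ that maps to $\widehat M^\rig$ and is
immersed in $\widehat W^\rig$. Restrict to a general fibre of its map to
$B^\rig$. We obtain a fixed nodal curve over $\IK$, again denoted by $C$, and a
family of perturbed stable sections over $C$. It is parametrised by a polydisc
$Q$ immersed in $\widehat W^\rig$, and
\begin{equation}\label{eq:Q}
\dim Q\geq\chi+\dim V.
\end{equation}
We shrink $Q$ around a general point whenever convenient. In particular, we
assume that the dual graph of the expansion is constant, and so is the set of
main components that map into $E$.

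Let $\nu:\coprod C_c\to C$ be the normalisation, where $C_c$ has genus $g_c$
and $d_c=\deg L|_{C_c}$. The main components give sections over the curves
$C_c$. At a general point of $Q$, let $\kt$ be the pull-back of the vertical
tangent bundle along these sections. It has rank $N$ and degree $(m+r)ld_c$ on
$C_c$. Hence
\begin{equation}\label{eq:chi}
\chi(\nu_*\kt)=\chi+N\cdot\#\{\text{nodes of }C\}.
\end{equation}
The kernel $\kt'$ of $\kt\to\h\otimes\nu^*L^l$ is a symplectic bundle with
values in $\nu^*L^l$. Hamiltonian vector fields define a map
$\kg\to\nu_*\kt'$.

Let $\delta$ be a tangent vector of $Q$ and let $\delta_V\in V_\IK$ be its
image. Differentiating the sections in local trivialisations gives a \v Cech
$0$-cochain $\xi(\delta)$ of $\nu_*\kt$. Its coboundary is the image of the
cocycle $\kappa(\delta_V)$. Since $Q$ is immersed, $\delta$ is determined by
$\delta_V$, by $d\pi(\xi(\delta))$, and by the derivatives of the points $y_i$.

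\begin{lemma}\label{lemma:Count} --- Let $\kg\to\kn$ be a map of coherent
sheaves on $C$ that is surjective on $H^1$. The pairs $(w,\xi)$, where
$w\in V_\IK$ and $\xi$ is a $0$-cochain of $\kn$ whose coboundary is the image
of $\kappa(w)$, form a vector space of dimension $\dim V+\chi(\kn)$.
\end{lemma}

\begin{proof} The pairs with $w=0$ form $H^0(\kn)$. The vectors $w$ that occur
form the kernel of $V_\IK\to H^1(\kn)$, and this map is surjective by Lemma
\ref{lemma:KS}.
\end{proof}

\begin{lemma}\label{lemma:Degenerate} --- No main component maps into $E$.
\end{lemma}

\begin{proof} Suppose that $C_{c_0}$ maps into $E$. The bundle $\h_L$ was not
perturbed, so projection to it gives a map
$\lambda:Q\to\h\otimes H^0(C,L^l)$. On $C_{c_0}$ the section $\lambda$ takes
values in a wall. As $h^0(C_c,L^l)\le ld_c+1$, the rank of $\lambda$ is at most
\begin{equation}\label{eq:lambda}
r\sum_c(ld_c+1)-(ld_{c_0}+1).
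\end{equation}

Let $Q'$ be a general fibre of $\lambda$, and work at a general point of $Q'$.
For $\delta$ tangent to $Q'$, the cochain $\xi(\delta)$ lies in $\kt'$. On
$C_c$ consider the vector bundle dual to the pull-back of $\Omega^1_{\kx/\h}$
by $s$. Let $\kn_c$ be its subsheaf generated locally by the Hamiltonian vector
fields and by all the $d\pi(\xi(\delta))$. This does not depend on the
trivialisation, because the local components of $\xi(\delta)$ differ by
Hamiltonian vector fields.

For general $z\in C_c$, the points $s(z)$ lie in the fixed fibre
$X_{\lambda(z)}$, and the rank of the Poisson tensor at $s(z)$ is locally
constant on $Q'$. By Theorem \ref{th:Kaledin} these points lie in one
symplectic leaf. Hence $\kn_c$ is generically the tangent space of that leaf,
and is generically spanned by Hamiltonian vector fields.

The symplectic forms of the leaves give a generically non-degenerate
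meromorphic pairing $\wedge^2\kn_c\to L^l$. This pairing is regular. Indeed, by
the last assertion of Theorem \ref{th:Kaledin}, its value on two generators is
the value of $\omega$ on their lifts to $\kt'$. Taking the Pfaffian and using
$\mathrm{rk}\,\kn_c\leq 2m$, we find
$$\deg\kn_c\le mld_c,\qquad\chi(\kn_c)\le mld_c+2m.$$

The map $\kg\to\bigoplus\nu_*\kn_c$ has torsion cokernel, so Lemma
\ref{lemma:Count} applies to it. Allowing $N$ parameters for each point $y_i$,
we obtain
$$\dim Q'\le\dim V+\sum_c(mld_c+2m)+nN.$$
The curve $C$ has at most $e+1$ components. Adding \eqref{eq:lambda} gives
$$\dim Q\le\dim V+(m+r)ld+N(e+1+n)-ld_{c_0}
=\dim V+\chi+N(g+n+e)-ld_{c_0}.$$
As $d_{c_0}>N(g+n+e)$, this contradicts \eqref{eq:Q}.
\end{proof}

\begin{lemma}\label{lemma:Bubbles} --- There are no bubbles.
\end{lemma}

\begin{proof} By stability, the map $u$ is non-constant on each bubble. The
image of a bubble is therefore a connected curve in a fibre of $\pi$, and it
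lies in $E$. Suppose that there is a bubble. We define a subsheaf
$\kn\subset\nu_*\kt$ by the following linear conditions, which all the cochains
$\xi(\delta)$ satisfy.

1. At a node without a bubble, the values on the two branches agree. These are
$N$ conditions.

2. At a node with a bubble, the values of $u$ on the two branches give a point
of $F$. After shrinking $Q$, this point stays in one stratum. We require the
pair of values to be tangent to that stratum. By Lemma \ref{lemma:Small}, these
are at least $N+1$ conditions.

3. At a marked point $p_i$ with a bubble, the value of $u$ on the main
component and the point $y_i$ give a point of $F$. Let $A_i$ be the tangent
space of its stratum. Let $A_i'$ and $A_i''$ be the image and the kernel of the
first projection on $A_i$. We require the value at $p_i$ to lie in $A_i'$. The
derivative of $y_i$ is then determined up to an element of $A_i''$, and
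$$(N-\dim A_i')-\dim A_i''=N-\dim A_i\geq1.$$
At a marked point without a bubble we impose nothing, and the derivative of
$y_i$ is determined by $\xi(\delta)$.

4. If there are bubbles over unmarked smooth points, we choose one such point
$z$. It may move with the parameters in $Q$, but $u(z)$ stays in one stratum of
$E$. We require the value at $z$ to lie in the span of the tangent space of
this stratum and of the derivative of $u$ along the curve. By Lemma
\ref{lemma:Small}, this is at least one condition.

The strata are invariant under Hamiltonian vector fields and under $T$. So the
conditions are independent of the trivialisations, and $\kn$ contains the image
of $\kg$. By Lemma \ref{lemma:Degenerate}, the map $\kg\to\kn\cap\nu_*\kt'$ has
torsion cokernel. The image of $\kn$ in $\h\otimes\nu_*\nu^*L^l$ contains all
sections that vanish on a certain set of at most $2e+n+1$ points of the
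normalisation. As $ld_c>2g_c-2+(2e+n+1)$, this image has no first cohomology.
Thus $H^1(\kg)\to H^1(\kn)$ is surjective. Lemma \ref{lemma:Count} and
\eqref{eq:chi} now give
$$\dim Q\le\dim V+\chi(\kn)+\sum_i\dim A_i''\le\dim V+\chi-1,$$
again in contradiction to \eqref{eq:Q}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:Dimension}] We have shown that, if
$\dim Z_\beta\geq v+\dim V$, then $\beta$ is the degree of a perturbed section
$u$ without bubbles, no component of which maps into $E$. It remains to bound
such degrees.

Let $\kl$ be one of the bundles $\kl_i^{\pm1}$. Since
$H^2(\ky_L,\ko)=0$, the bundle $\kl_L$ extends to $\widehat\ky_L$. Over an
affine open subset of the family of curves we also have $H^1(\ky_L,\ko)=0$, so
the extension is constant in a local trivialisation of the deformation. Its
direct image on $\widehat\kx_L$ is therefore a coherent sheaf $\kf$ that
reduces to $(\pi_*\kl)_L$ modulo $\m$.

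Choose homogeneous generators of the $R$-module $\Gamma(\ky,\kl)$, of weights
$t_j$, and let $t>\max t_j$. Modulo $\m$, the sheaf $s^*\kf\otimes L^t$ is a
quotient of $\bigoplus L^{t-t_j}$, and so its first cohomology on the fibres
vanishes. As in Lemma \ref{lemma:KS}, the same holds over all of $\widehat W$.
The map $s^*\kf\to u^*\kl$ is surjective outside $u^{-1}(E)$. Hence
$H^1(C,u^*\kl\otimes L^t)=0$, and Riemann--Roch gives
$$\deg u^*\kl\geq g-1-td.$$
The right hand side does not depend on $\beta$. Applied to $\kl_i$ and to
$\kl_i^{-1}$, this bounds $\beta_i$ from both sides.
\end{proof}

This completes the proof of Theorem \ref{th:polynomial}.

\section{The denominator}\label{section:Denominator}

For $k\in\IZ$ consider the Seidel matrix
$S_k=\big(\Omega(\IP^1,\ko(k);e_{\mu'},e^\mu)\big)_{\mu,\mu'}$, where the base
is a point. Lemma \ref{lemma:Horizontal} gives $S_kS_{-k}=S_0$. The constant
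sections contribute the identity matrix to $S_0$, and all other terms have
positive degree in $q$. Hence $\det S_k\neq0$.

From now on we fix $k=2N+1$ and write $S=S_k$. By Theorem \ref{th:polynomial},
the entries of $S$ are Laurent polynomials in $q$.

\begin{proposition}\label{prop:Delta} --- There is a polynomial
$\Delta\in\IQ[q]$ with $\Delta(0)=1$ such that $\det S$ is the product of
$\Delta$, a Laurent monomial in $q$, and an element of $\IF^*$. The zero set of
$\Delta$ is as described in Theorem \ref{th:poles}.
\end{proposition}

\begin{proof} Let $A_i(a)$ be the matrix of quantum multiplication by
$c_1^T(\kl_i)$. The evaluation maps to $Y$ are proper, so each coefficient of
$A_i$ in $q$ is polynomial in $a$. For degree reasons $\tr A_i(a)$ is a linear
form in $a$ with coefficients in $\IQ[[q]]$.

Including the equivariant parameter $t$ for the rotation of $\IP^1$ turns $S$
into the shift operator $S(t)$, with $S(0)=S$. It intertwines the quantum
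connections $t\,q_i\partial_{q_i}\pm A_i$ at the parameters $a$ and
$a\pm kt\sigma$, up to a monomial factor that depends on the normalisation of
degrees (\cite[\S 8.2]{MO}, \cite[\S 3]{Iritani}). Multiply this relation by
$S(t)^{-1}$, take the trace, divide by $t$ and put $t=0$. We get
\begin{equation}\label{eq:logdet}
q_i\partial_{q_i}\log\det S=c_i\pm k\tr A_i(\sigma)\in\IQ[[q]]
\end{equation}
with constants $c_i\in\IQ$. Integrating the non-constant terms and
exponentiating gives a series $\Delta\in\IQ[[q]]$ with $\Delta(0)=1$. The
quotient $\det S/\Delta$ is an eigenvector of all the operators
$q_i\partial_{q_i}$, and hence a monomial. As $\det S$ is a Laurent polynomial,
$\Delta$ is a polynomial.

To locate its zeros we use the deformation argument of \cite{BMO}. Let
$\beta\neq0$. A curve of class $\beta$ can occur in a fibre of $\ky$ only over
the intersection of $\beta^\perp$ with the union of the walls. Let
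$\h'\subset\h$ be a linear subspace that meets this set only in $0$. The spaces
of genus $0$ stable maps of class $\beta$ to $Y$ and to $\ky|_{\h'}$ then have
the same support, and their virtual classes differ by the factor
$\hbar^{\dim\h'}$. We can always take $\dim\h'=1$. So the part of $\tr A_i(a)$
that depends on $q$ is $\hbar(a)$ times a series in $\IQ[[q]]$. By
\eqref{eq:logdet}, the zero set of $\Delta$ in $(\IC^*)^r$ is the union of the
polar sets of the $\tr A_i$.

If $\beta^\perp$ is not a wall, we can take $\dim\h'=2$. The coefficient of
$q^\beta$ in $\tr A_i$ is then a linear form divisible by $\hbar^2$, so it
vanishes. Thus $\log\Delta$ is a sum of power series in finitely many monomials
$q^{\alpha_1},\dots,q^{\alpha_j}$, where each $\alpha_i^\perp$ is a wall.
Suppose that none of these monomials is constant on some component $Z$ of the
zero set. Choose invariant vector fields $\partial_i$ on the torus that kill
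$q^{\alpha_i}$ and are not tangent to $Z$. Then
$\partial_1\cdots\partial_j\log\Delta$ is zero, and yet has a pole of order $j$
along $Z$. This is absurd.
\end{proof}

\section{Change of the line bundle}\label{section:Untwisting}

It remains to prove Theorem \ref{th:main} for this polynomial $\Delta$. Put
$\kr=\IF[q^{\pm1},\Delta^{-1}]$. We call a series with coefficients in
$H^*(B)\otimes\IF$ \emph{rational up to degree $j$} if its components in
$H^i(B)$ have coefficients in $\kr$ for all $i\le j$. This property is stable
under sums, products and pull-backs. It is also stable under the shifts of
Proposition \ref{prop:Axioms} (3), since $\kr$ is closed under differentiation
in $a$.

Let $C\to\Mbar=\Mbar_{g,n}$ be the universal curve. For a non-empty set $J$ of
markings we define a divisor $D_J\subset C$. If $J=\{i\}$, it is the section
$p_i$. If $|J|\geq2$, consider the smooth boundary divisor
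$$G_J\cong\Mbar_{g,n-|J|+1}\times\Mbar_{0,|J|+1}\subset\Mbar,$$
whenever it exists. Over $G_J$ the curve is a union $C_1\cup C_2$, where $C_2$
has genus $0$ and carries the markings in $J$. We put $D_J=C_2$. Let
$\Lambda_{g,n}$ be the group of line bundles generated by the $\ko_C(kD_J)$.

The restrictions of a bundle in $\Lambda_{g,n}$ to $C_1$ and $C_2$ come from
$\Lambda_{g,n-|J|+1}$ and $\Lambda_{0,|J|+1}$, up to line bundles from $G_J$.
Indeed, a divisor $D_{J'}$ other than $C_i$ meets $C_i$ in a divisor of the
same kind, in the pull-back of a divisor on $G_J$, or not at all. The
self-intersections are computed from the fact that $C_1+C_2$ is the pull-back
of $G_J$.

We prove the following statement by induction on $j$. It is empty for $j<0$.
\begin{itemize}
\item[$(*_j)$] For all $g$, $n$ and all $L\in\Lambda_{g,n}$, the classes
$\Omega(C,L;\gamma_1,\dots,\gamma_n)$ are rational up to degree $j$.
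\end{itemize}

\begin{lemma}\label{lemma:Vertical} --- Assume $(*_{j-1})$. If
$L\in\Lambda_{g,n}$ and $|J|\geq2$, then $\Omega(C,L(kD_J))-\Omega(C,L)$ is
rational up to degree $j$, for any insertions.
\end{lemma}

\begin{proof} Write $G=G_J$, let $\iota:G\to\Mbar$ be the inclusion, and let
$A$ be its normal bundle. Blow up $\Mbar\times\IA^1$ along $G\times\{0\}$. The
fibre over $0$ is $\Mbar\cup\Pi$, where $p:\Pi\to G$ is the projective
completion of $A$. The strict transform $\widetilde G$ of $G\times\IA^1$ is
disjoint from this copy of $\Mbar$ and meets $\Pi$ in the zero section $G_0$.
Let $G_\infty=\Mbar\cap\Pi$ be the section at infinity.

Pull the curve back to the blow-up. At the node $z=C_1\cap C_2$ it has the
local equation $xy=st$, where $s$ and $t$ define $\Pi$ and $\widetilde G$, and
$x$ vanishes on $C_1$. Now blow up the Weil divisor $C_1\times_G\widetilde G$,
whose ideal is $(x,t)$. The two charts are
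$$t=xt',\ \ y=st'\qquad\text{and}\qquad x=tx',\ \ s=x'y.$$
They show that the result is again a family of nodal curves. The strict
transform $D$ of $C_2\times_G\widetilde G$ is a Cartier divisor: it is given by
$t'=0$ in the first chart and is empty in the second. We equip the family with
the line bundle $L(kD)$.

Over $\Mbar\times\{1\}$ this gives $(C,L(kD_J))$. Over the component $\Mbar$ of
the central fibre it gives $(C,L)$. Let $\Theta$ be the twisted class of its
restriction to $\Pi$. The fibres over $0$ and $1$ are homologous, so
\begin{equation}\label{eq:Difference}
\Omega(C,L(kD_J))-\Omega(C,L)=\iota_*p_*\Theta.
\end{equation}
We have to show that $p_*\Theta$ is rational up to degree $j-2$.

By the charts, the family over $\Pi$ consists of $C_1\times_G\Pi$, glued along
the strict transform of $z$ to the blow-up of $C_2\times_G\Pi$ in
$z\times_GG_0$. The divisor $D$ restricts to the strict transform of
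$C_2\times_GG_0$. This description still makes sense if we replace $G$ by
$G\times\IP^h$ and $A$ by $A\boxtimes\ko(1)$. We do so for all $h$, write
$\eta$ for the hyperplane class, and obtain power series in $\eta$ with
coefficients on $G$. The original class $p_*\Theta$ is the constant term. Since
$[G_0]-[G_\infty]=\eta+c_1(A)$ on the $\IP^1$-bundle,
\begin{equation}\label{eq:Localisation}
(\eta+c_1(A))\,p_*\Theta=\Theta|_{G_0}-\Theta|_{G_\infty}.
\end{equation}

Over $G_\infty$ the family is $(C_1\cup C_2,L)$. Over $G_0$ it is a chain
$C_1\cup P\cup C_2$, where $P$ is a $\IP^1$-bundle. There the line bundle is
$L$ on $C_1$, has degree $k$ on $P$, and is
$L(-kz)\otimes(A\boxtimes\ko(1))^k$ on $C_2$. By Proposition \ref{prop:Axioms}
(2), both restrictions of $\Theta$ are sums of products of the classes of these
pieces. The classes of $P$ are Laurent polynomials, by Theorem
\ref{th:polynomial}. Those of $C_1$ and $C_2$ are controlled by $(*_{j-1})$ and
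Proposition \ref{prop:Axioms} (3). So the coefficient of each power of $\eta$
on the right of \eqref{eq:Localisation} is rational up to degree $j-1$ on $G$.
We multiply by the finite sum
$(\eta+c_1(A))^{-1}=\sum_i(-c_1(A))^i\eta^{-i-1}$ and take the constant term.
This shows that $p_*\Theta$ is rational up to degree $j-1$.
\end{proof}

\begin{proposition}\label{prop:Change} --- Assume $(*_{j-1})$, and let
$L,L'\in\Lambda_{g,n}$. Then each class $\Omega(C,L;\gamma_1,\dots,\gamma_n)$
is the sum of a class that is rational up to degree $j$ and of a linear
combination of the classes $\Omega(C,L';e_{\mu_1},\dots,e_{\mu_n})$ with
coefficients in $H^*(\Mbar)\otimes\kr$.
\end{proposition}

\begin{proof} The asserted relation between $L$ and $L'$ is transitive. So we
may assume that $L'=L(\pm kD_J)$. For $|J|\geq2$ we apply Lemma
\ref{lemma:Vertical}. For $|J|=1$, Lemma \ref{lemma:Horizontal} relates the two
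systems of classes by the matrix $\big(\Omega(P,L_P;e_{\mu'},e^\mu)\big)$. Its
entries are Laurent polynomials by Theorem \ref{th:polynomial}, and its
component in $H^0(\Mbar)$ is $S$. It is therefore invertible over
$H^*(\Mbar)\otimes\kr$.
\end{proof}

The bundles in $\Lambda_{g,n}$ have degree $0$ on some components of some
stable curves, so Theorem \ref{th:polynomial} does not apply to them directly.
We remedy this by adding marked points.

\begin{lemma}\label{lemma:Positive} --- Given $g$ and $n$, there are an integer
$n'\geq n$, a smooth projective variety $B$, a morphism $B\to\Mbar_{g,n'}$ and
a line bundle $L\in\Lambda_{g,n'}$ with the following properties. The composite
$B\to\Mbar_{g,n}$ is surjective, and $L$ has positive degree on every component
of every fibre over $B$.
\end{lemma}

\begin{proof} Start with a projective variety that is finite and surjective
over $\Mbar_{g,n}$. By \cite[Lemma 5.2]{deJong-Alterations}, after a projective
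alteration the curve acquires finitely many sections such that each component
of each fibre meets one of them in a smooth point of the fibre. We add these
sections to the markings, discarding repetitions. After a further alteration
the base $B$ is smooth, and the sections define a morphism
$B\to\Mbar_{g,n'}$.

Let $L=\ko(k\sum D_J)$, where $J$ runs through the non-empty sets that contain
at most one of the first $n$ markings. In a fibre over $B$, call a subcurve a
\emph{tail} if it is the fibre of one of these divisors $D_J$ with $|J|\geq2$.
A marked point contributes $k$ to the degree of $L$ on its component. A tail
contributes $k$ on the component to which it is attached, and $-k$ on its own
component through the attaching node.

A component inside a tail receives exactly one negative contribution. By
stability, it receives at least two positive ones. A component outside the
tails receives no negative contribution, and we claim that it carries a marked
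point or a tail. If it is contracted when the additional markings are
forgotten, it lies on a chain over a node, and the claim follows from
stability. Otherwise the claim follows from the choice of the sections.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:main}] Assume $(*_{j-1})$ and fix $g$
and $n$. Take $n'$, $B$ and $L$ as in Lemma \ref{lemma:Positive}. After
replacing $L$ by a power, Theorem \ref{th:polynomial} applies over $B$. So the
pull-backs to $B$ of the classes $\Omega(C,L)$ on $\Mbar_{g,n'}$ are Laurent
polynomials. By Proposition \ref{prop:Change}, the pull-back to $B$ of
$$\Omega(C,\ko_C;\gamma_1,\dots,\gamma_n,1,\dots,1)
=\Omega_{g,n'}(\gamma_1,\dots,\gamma_n,1,\dots,1)$$
is rational up to degree $j$. By the unit axiom \cite{Behrend}, this is also
the pull-back of $\Omega_{g,n}(\gamma_1,\dots,\gamma_n)$. The map
$H^*(\Mbar_{g,n})\to H^*(B)$ is injective, so
$\Omega_{g,n}(\gamma_1,\dots,\gamma_n)$ is rational up to degree $j$.
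Proposition \ref{prop:Change} with $L'=\ko_C$ now gives $(*_j)$.

Hence $(*_j)$ holds for all $j$, and all Gromov--Witten classes have
coefficients in $\kr$. These coefficients are power series in $q$ and
$\Delta(0)=1$, so they lie in $\IF[q,\Delta^{-1}]$. Together with Proposition
\ref{prop:Delta}, this also proves Theorem \ref{th:poles}.
\end{proof}

\begin{thebibliography}{99}

\bibitem{Behrend} K.~Behrend, \emph{Gromov--Witten invariants in algebraic
geometry}, Invent. Math. 127 (1997).

\bibitem{BF} K.~Behrend, B.~Fantechi, \emph{The intrinsic normal cone}, Invent.
Math. 128 (1997).

\bibitem{BMO} A.~Braverman, D.~Maulik, A.~Okounkov, \emph{Quantum cohomology of
the Springer resolution}, Adv. Math. 227 (2011).

\bibitem{CFK} I.~Ciocan-Fontanine, M.~Kapranov, \emph{Virtual fundamental
classes via dg-manifolds}, Geom. Topol. 13 (2009).

\bibitem{Danilenko} I.~Danilenko, \emph{Quantum differential equation for
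slices of the affine Grassmannian}, preprint (2022).

\bibitem{EG} D.~Edidin, W.~Graham, \emph{Riemann--Roch for equivariant Chow
groups}, Duke Math. J. 102 (2000).

\bibitem{FG} B.~Fantechi, L.~G\"ottsche, \emph{Riemann--Roch theorems and
elliptic genus for virtually smooth schemes}, Geom. Topol. 14 (2010).

\bibitem{Iritani} H.~Iritani, \emph{Shift operators and toric mirror theorem},
Geom. Topol. 21 (2017).

\bibitem{deJong-Rigid} A.~J.~de Jong, \emph{Crystalline Dieudonn\'e module
theory via formal and rigid geometry}, Publ. Math. IH\'ES 82 (1995).

\bibitem{deJong-Alterations} A.~J.~de Jong, \emph{Smoothness, semi-stability
and alterations}, Publ. Math. IH\'ES 83 (1996).

\bibitem{Kaledin} D.~Kaledin, \emph{Symplectic singularities from the Poisson
point of view}, J. Reine Angew. Math. 600 (2006).

\bibitem{LiRuan} A.-M.~Li, Y.~Ruan, \emph{Symplectic surgery and Gromov--Witten
invariants of Calabi--Yau 3-folds}, Invent. Math. 145 (2001).

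\bibitem{Maulik} D.~Maulik, \emph{Gromov--Witten theory of $A_n$-resolutions},
Geom. Topol. 13 (2009).

\bibitem{MO} D.~Maulik, A.~Okounkov, \emph{Quantum groups and quantum
cohomology}, Ast\'erisque 408 (2019).

\bibitem{McBreenShenfeld} M.~McBreen, D.~Shenfeld, \emph{Quantum cohomology of
hypertoric varieties}, Lett. Math. Phys. 103 (2013).

\bibitem{Namikawa-Flops} Y.~Namikawa, \emph{Flops and Poisson deformations of
symplectic varieties}, Publ. Res. Inst. Math. Sci. 44 (2008).

\bibitem{Namikawa-Affine} Y.~Namikawa, \emph{Poisson deformations of affine
symplectic varieties}, Duke Math. J. 156 (2011).

\bibitem{Namikawa-Birational} Y.~Namikawa, \emph{Poisson deformations and
birational geometry}, J. Math. Sci. Univ. Tokyo 22 (2015).

\bibitem{Namikawa-Notes} Y.~Namikawa, \emph{Notes on Poisson deformations of
symplectic varieties}, arXiv:2601.01131.

\bibitem{Okounkov} A.~Okounkov, \emph{Enumerative geometry and geometric
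representation theory}, in: Algebraic Geometry, Salt Lake City 2015, Proc.
Sympos. Pure Math. 97.1 (2018).

\bibitem{PT} R.~Pandharipande, H.-H.~Tseng, \emph{Higher genus Gromov--Witten
theory of $\mathrm{Hilb}^n(\IC^2)$ and CohFTs associated to local curves},
Forum Math. Pi 7 (2019).

\bibitem{Pardon} J.~Pardon, \emph{Universally counting curves in Calabi--Yau
threefolds}, arXiv:2308.02948.

\bibitem{RS} C.~Ravi, B.~Sreedhar, \emph{Virtual equivariant
Grothendieck--Riemann--Roch formula}, Doc. Math. 26 (2021).

\bibitem{STV} T.~Sch\"urg, B.~To\"en, G.~Vezzosi, \emph{Derived algebraic
geometry, determinants of perfect complexes, and applications to obstruction
theories for maps and complexes}, J. Reine Angew. Math. 702 (2015).

\bibitem{Seidel} P.~Seidel, \emph{$\pi_1$ of symplectic automorphism groups and
invertibles in quantum homology rings}, Geom. Funct. Anal. 7 (1997).

\bibitem{Su} C.~Su, \emph{Equivariant quantum cohomology of cotangent bundle of
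$G/P$}, Adv. Math. 289 (2016).

\end{thebibliography}

\end{document}
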